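\documentclass[12pt,a4paper]{amsart}

\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lw}{lw}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\def\T{{\mathbb T}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
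\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\fS{{\mathfrak S}}

\begin{document}

\title[Ruled toric hypersurfaces]
{Ruled toric hypersurfaces and lattice polytopes of width one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generic toric hypersurface with Newton polytope $P$ is defined by a
Laurent polynomial whose coefficients are independent variables. We show
that if it is rational, or merely ruled, over the field of its
coefficients, then $P$ has lattice width one. This proves a conjecture of
Batyrev in all dimensions. The result is a special case of a theorem on
arbitrary base point free linear systems. By that theorem, a complex
projective variety is covered by lines if its generic hyperplane section
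is ruled, and by lines or conics if this section is birational to a conic
bundle. The proof counts rational curves through a point modulo a prime
number, using Morava $K$-theory of large height.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Let $M\cong\Z^d$ be a lattice with dual lattice $N$, and let
$P\subset M_\R$ be a $d$-dimensional lattice polytope.

\begin{dfn}
The {\bf lattice width} of $P$ is the positive integer
\[ \lw(P):=\min_{\nu\in N\setminus\{0\}}
\Big(\max_{m\in P}\langle m,\nu\rangle-\min_{m\in P}\langle m,\nu\rangle\Big). \]
Thus $\lw(P)=1$ means that $P$ has a lattice projection onto $[0,1]$.
\end{dfn}

\begin{dfn}
Let $A\subset P\cap M$ be a set containing all vertices of $P$, and let
$K:=\C(c_m\mid m\in A)$ be the field of rational functions in the
variables $c_m$. We call
\[ Z_A:=\Big\{\sum_{m\in A}c_m{\bf t}^m=0\Big\}\subset\T^d_K \]
a {\bf generic toric hypersurface} with Newton polytope $P$.
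\end{dfn}

\begin{dfn}
An integral variety $Z$ over a field $K$ is {\bf ruled} if $K(Z)$ is the
function field of $\P^1_{K'}$ for some intermediate field
$K\subset K'\subset K(Z)$. It is {\bf birational to a conic bundle} if
$K(Z)$ is the function field of a smooth conic over such a field $K'$.
Both notions, as well as rationality, always refer to the field $K$ and
not to its algebraic closure.
\end{dfn}

\begin{rem}\label{easy}
The variety $Z_A$ is integral, because its equation is linear in the
$c_m$. If $\lw(P)=1$, then in suitable coordinates this equation can be
solved for $t_d$, so $Z_A$ is rational.
\end{rem}

In his study of Newton polytopes of hypersurfaces of negative Kodaira
dimension, Batyrev conjectured that no other polytope forces rationality.

\begin{conj}\cite[Conjecture 4.4]{Ba23}\label{conj}
If all toric hypersurfaces with Newton polytope $P$, over all fields, are
irreducible and rational, then $\lw(P)=1$.
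\end{conj}

We prove this in a stronger form. It is enough to test one hypersurface,
and it is enough that this hypersurface be ruled.

\begin{theorem}\label{main}
For $d\geq2$ the following conditions are equivalent:

{\rm (i)} $\lw(P)=1$;

{\rm (ii)} $Z_A$ is rational;

{\rm (iii)} $Z_A$ is ruled.

\noindent
If $\lw(P)\geq3$, then $Z_A$ is not even birational to a conic bundle.
Conjecture \ref{conj} holds in every dimension.
\end{theorem}

The torus action is used only to bound the degrees of rational curves.
The general statement concerns the following objects.

\begin{dfn}\label{gen}
Let $X$ be a smooth connected complex projective variety, $L$ a line
bundle on $X$, and $V\subset H^0(X,L)$ a base point free subspace with
$\dim V\geq 2$. We regard $V$ as an affine space and put
\[ U:=\{(x,f)\in X\times V\mid f(x)=0\}. \]
The generic fibre $Z_V$ of $U\to V$ is the {\bf generic member} of the
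linear system. It is a variety over $K:=\C(V)$.
\end{dfn}

\begin{theorem}\label{general}
Let $x_0\in X$ be a point.

{\rm (i)} If $L\cdot C\geq2$ for every rational curve $C\subset X$ through
$x_0$, then $Z_V$ is not ruled.

{\rm (ii)} If $L\cdot C\geq3$ for every rational curve $C\subset X$
through $x_0$, then $Z_V$ is not birational to a conic bundle.
\end{theorem}

\begin{rem}
Batyrev verified his conjecture for $d=2$ \cite[Example 4.5]{Ba23}. In
higher dimension $Z_A$ can be unirational over $K$ although $\lw(P)\geq2$.
This happens for the Newton simplices of the Klein cubics of odd dimension
(Example \ref{Klein}), the first of which is covered by the theorem of
Clemens and Griffiths \cite{CG72}. Degeneration methods prove stable
irrationality for many Newton polytopes \cite{NO22,Mo23}, and by now for
very general hypersurfaces of degree at least $4$ in every dimension
\cite{Ho26,BBPZ26}. They need a supply of degenerations, whereas an empty
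simplex has no non-trivial lattice subdivision. The proof that a very
general cubic fourfold is irrational \cite{KKPY25} uses quantum
cohomology together with the fact that the centres of blow-ups have
dimension at most two. Our argument needs no information on these centres.

Ito showed that $\lw(P)=1$ if and only if the polarized toric variety of
$P$ is covered by lines \cite{It15}. Thus Theorem \ref{general}(i) extends
the conjecture beyond toric geometry. Neither theorem decides rationality
over the algebraic closure of $K$. For instance, both apply to cubic
surfaces.
\end{rem}

\begin{rem}
The proof starts from the following observation. On a smooth rational
curve of $L$-degree $e$, the sections of $L$ vanishing at a point $x$ are
filtered by the powers $\omega,\omega^2,\dots,\omega^e$ of the cotangent
line at $x$. This gives the factor $e!$ familiar from Givental's work
\cite{Gi96}. It suggests that all counts of rational curves through a point
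of $Z_V$ are even in case (i), whereas a ruling has exactly one curve
through a general point.

The ruling lives on another birational model, so the two counts must be
compared. For rational Gromov--Witten invariants such a comparison is due
to Hu, Li and Ruan \cite{HLR08}. Ours is modelled on the master space and
the Fourier transform of Iritani \cite{Ir23}, and uses a version of the
scaled curves of Woodward \cite{Wo15}. Rational invariants have
denominators and cannot be reduced modulo a prime. The idea of replacing
them by invariants in Morava $K$-theory is due to Abouzaid and Blumberg
\cite{AB21} and to Abouzaid, McLean and Smith \cite{AMS21,AMS23}.
\end{rem}

\section{The proof of Theorems \ref{main} and \ref{general}}

We begin with the reduction of the first theorem to the second.

\medskip

\noindent
{\bf Proof of Theorem \ref{main}.}
Let $X$ be a smooth projective toric variety whose fan refines the normal
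fan of $P$, and let $L$ be the line bundle defined by $P$. The monomials
${\bf t}^m$ $(m\in A)$ span a base point free subspace $V\subset H^0(X,L)$,
and $Z_A$ is a dense open subset of $Z_V$.

Let $C\subset X$ be a rational curve through $x_0:=1\in\T^d$. For a point
$q$ of its normalization, define $\nu_q\in N$ by
$\langle m,\nu_q\rangle={\rm ord}_q({\bf t}^m)$. The vectors $\nu_q$ are not
all zero, and their sum is zero. Therefore, for every $m\in P$,
\[ L\cdot C=-\sum_q\min_{m'\in P}\langle m',\nu_q\rangle
=\sum_q\Big(\langle m,\nu_q\rangle-\min_{m'\in P}\langle m',\nu_q\rangle\Big). \]
All terms on the right are non-negative. Choosing $m$ so as to maximize one
non-zero $\nu_q$, we obtain $L\cdot C\geq\lw(P)$.

Now Theorem \ref{general} gives (iii)$\Rightarrow$(i) and the statement on
conic bundles. The implication (i)$\Rightarrow$(ii) is Remark \ref{easy},
and (ii)$\Rightarrow$(iii) is clear. Conjecture \ref{conj} follows for
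$d\geq2$. For $d=1$ it holds because $Z_A$ is a point of degree $\lw(P)$
over $K$. \hfill $\Box$

\medskip

From now until the end of Section \ref{s-int} we fix $X,L,V,U$ as in
\ref{gen}, a point $x_0\in X$ and a prime $p$ such that
\begin{equation}\label{hyp}
L\cdot C\geq p\quad\text{for every rational curve $C\subset X$ through $x_0$.}
\end{equation}
The variety $U$ is projective over $V$. It is smooth, being the total space
of the vector bundle $\cE$ on $X$ defined by
\begin{equation}\label{kernel}
0\to\cE\to V\otimes\cO_X\to L\to0.
\end{equation}
We fix a very ample line bundle $H$ on $X$. For a curve class $\xi$ on a
variety over $X$ we write $\deg\xi:=H\cdot\xi$. All stable maps have genus
zero. The group $G:=\C^*$ acts on $U\times\A^1$ by scaling the coordinate
$t$ of $\A^1$.

\begin{dfn}
A {\bf master space} is a smooth $G$-variety $W$ with an equivariant
projective birational morphism $W\to U\times\A^1$ which is an isomorphism
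over $\{t\neq0\}$ and over $U_0\times\A^1$ for some dense open subset
$U_0\subset U$. We choose a point $u\in U_0$ and put $w:=(u,0)\in W$. Every
line bundle on $W$ is given the unique $G$-linearization which is trivial
at $w$.
\end{dfn}

In Section \ref{s-Mor} we define Euler classes $e(\cdot)$ and virtual
integrals in the Morava $K$-theory of height $n$ at the prime $p$. The
$G$-equivariant integrals take values in $\F_p[[\lambda]]$, where $\lambda$
is the Euler class of the standard character.

\begin{dfn}\label{I}
Fix a line bundle $\Theta$ on $W$ and put $\alpha:=e(\Theta)$. For
$0\neq\xi\in\Hom(\Pic W,\Z)$, let $\cM(W,\xi)$ be the proper derived stack
of stable maps $\varphi:(C,x,y)\to W$ of class $\xi$ with $\varphi(x)=w$.
Let $\psi$ be the Euler class of the tangent line $T_xC$. We put
\[ I_j(\xi):=\int_{\cM(W,\xi)}\psi^j\,\ev_y^*\alpha\;\in\;\F_p[[\lambda]],
\qquad j\geq0. \]
\end{dfn}

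The following statement is the heart of the paper. It will be proved in
Section \ref{s-int}.

\begin{prop}\label{vanish}
Let $b>0$. If the height $n$ is sufficiently large, then $I_j(\xi)=0$ for
all $j\geq0$ and all $\xi\neq0$ with $\deg\xi\leq b$.
\end{prop}

\noindent
{\bf Proof of Theorem \ref{general}.}
Put $(p,\delta):=(2,1)$ in case (i) and $(p,\delta):=(3,2)$ in case (ii).
Suppose that the conclusion fails. Then $\C(U)$ is the function field of a
smooth conic over a field $K'\supset\C(V)$, and this conic has a divisor of
degree $\delta$.

Write generators of $K'$ over $\C(V)$ as $s_1/s_0,\dots,s_l/s_0$, where the
$s_i$ are sections of a very ample line bundle $\cH$ on $U$. Let $W$ be a
functorial resolution of the blow-up of the ideal $(s_0,\dots,s_l,t)$ on
$U\times\A^1$. It is a master space. The sections $s_i$ and $t\sigma$
$(\sigma\in H^0(U,\cH))$ generate a line bundle $\cH'$ on $W$.

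The strict transform $U'\subset W$ of $U\times\{0\}$ is a component of the
fixed locus of $G$, so it is smooth. The restriction of $\cH'$ defines a
proper morphism $U'\to\P^l\times V$ whose generic fibre over its image is
our conic. Choose $u$ general. Then the fibre $C_w$ through $w$ is a smooth
rational curve with trivial normal bundle in $U'$, and some line bundle on
$U'$ has degree $\delta$ on $C_w$. This bundle extends to a line bundle
$\Theta$ on $W$. Indeed, the Bia{\l}ynicki-Birula cell of the fixed divisor
$U'$ is open in the smooth variety $W$ and retracts onto $U'$.

Let $\ell$ be the class of $C_w$, and consider a stable map of class $\ell$
through $w$. It is constant over $V\times\A^1$, and $\cH'$ has degree zero
on each of its components. Some non-contracted component passes through
$w$. Since $\{t=0\}$ coincides with $U'$ near $w$, the image of this
component lies in $U'$, and so it equals $C_w$. Comparing degrees with
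respect to an ample bundle, we see that this component is mapped
isomorphically and that all others are contracted. Thus the points of
$\cM(W,\ell)$ correspond to the positions of $y$ on $C_w$.

The function $t$ induces a non-zero homomorphism
$N_{U'/W}|_{C_w}\to\cO_{C_w}$. Hence $N_{U'/W}|_{C_w}\cong\cO(-k)$ with
$k\geq0$, and $G$ acts on this bundle with weight one. It follows that
\[ H^0(C_w,N_{C_w/W}(-x))=0,\qquad H^1(C_w,N_{C_w/W}(-x))\cong\C^k, \]
where $\C^k$ has weight one. So the classical truncation of $\cM(W,\ell)$
is the smooth curve $C_w$, and its obstruction bundle has Euler class
$\lambda^k$. By \ref{rules}(iii), for every height $n$,
\[ I_0(\ell)=\lambda^k\int_{C_w}e(\Theta)=\delta\lambda^k\neq0
\quad\text{in }\F_p[[\lambda]]. \]
This contradicts Proposition \ref{vanish}. \hfill $\Box$

\section{Integrals in Morava $K$-theory}\label{s-Mor}

This section collects known facts in the form in which we use them. Let
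$h^*$ be the $2$-periodic Morava $K$-theory of height $n$ with
$h^0({\rm pt})=\F_p$, and write $h:=h^0$. A complex vector bundle $\cG$ on a
space $Y$ has an Euler class $e(\cG)\in h(Y)$, which is multiplicative in
exact sequences. Tensor products of line bundles are described by a formal
group law $+_h$, whose $k$-series satisfy
\begin{equation}\label{pseries}
[p](z)=z^{p^n},\qquad [k](z)=\text{unit}\cdot(\text{a power of }z)
\quad(k\neq0).
\end{equation}

All our stacks are quotients of quasi-projective (derived) schemes by
linearized actions of reductive groups. For such a stack $\cM$, we denote
by $h(\cM)$ the cohomology of the Borel construction. It is the inverse
limit of the finite groups $h(Y_i)$, where the quasi-projective schemes
$Y_i$, smooth over $\cM$, are the usual finite-dimensional approximations.
We will use twice the following consequence of the existence of relative
cup products.

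\begin{rem}\label{cover}
If $\cM$ is covered by open substacks $O_1,\dots,O_k$, and if
$a_i\in h(\cM)$ vanishes on $O_i$ for each $i$, then $a_1\cdots a_k=0$.
\end{rem}

A quasi-smooth derived Deligne--Mumford stack $\cM$ has a virtual class in
algebraic cobordism. It is defined by deformation to the normal cone and is
compatible with products and Gysin pullbacks \cite{LS16,KP21}; see also
\cite{Kh19}. Its image in Borel--Moore $h$-homology defines a direct image
$i_*:h(\cM)\to h({\mathcal Y})$ for every representable projective morphism
$i$ to a smooth stack ${\mathcal Y}$. For morphisms which are not
representable we need Poincar\'e duality for orbifolds.

\begin{theorem}\cite{Ch13}, \cite[\S2.1]{AMS23}\label{PD}
Let $\cA$ be a smooth proper Deligne--Mumford quotient stack with diagonal
$\Delta$. Then the slant product with $\Delta_*(1)$ is an isomorphism
$h_*(\cA)\to h^{-*}(\cA)$. In particular, there is a unique class
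$[\cA]\in h_0(\cA)$ with $\Delta_*(1)/[\cA]=1$.
\end{theorem}

Indeed, the Mayer--Vietoris sequence reduces this to charts
$[\C^k/\Gamma]$. There the map becomes the norm
$h_*(B\Gamma)\to h^{-*}(B\Gamma)$, which is an isomorphism by \cite{GS96}.

\begin{dfn}
Let $\cM$ be a quasi-smooth Deligne--Mumford stack and $B$ a smooth
variety. A morphism $g:\cM\to B$ is {\bf admissible} if it lifts to a
representable projective morphism $i:\cM\to B\times\cA$ with $\cA$ as in
\ref{PD}. We put $g_*a:=(i_*a)/[\cA]$, and we write $\int_\cM a$ if $B$ is a
point. If $B$ is connected, the {\bf rank} of a class in $h(B)$ is its
restriction to any point.
\end{dfn}

If $T:=\C^*$ acts on all these data, we apply the definition to the
approximations of the Borel construction of $T$. This gives equivariant
direct images, and integrals with values in $h_T({\rm pt})=\F_p[[z]]$, where
$z$ is the Euler class of the standard character.

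\begin{rem}
For $p=2$ the ring spectrum $h$ is not commutative, but it is an algebra
over the commutative Morava $E$-theory. Euler classes, virtual classes and
the classes $[\cA]$ all come from $E$-theory (for the last see
\cite{AMS21}). We only integrate classes obtained from these by ring
operations, direct images and inversion. Such classes are central, so the
order of factors never matters.
\end{rem}

\begin{prop}\label{rules}
The following rules hold, with derived fibre products. The first four hold
equivariantly as well.

{\rm (i)} The map $g_*$ does not depend on $i$. If $\cM$ is a smooth
variety, it is the usual direct image.

{\rm (ii)} Let $g:\cM\to B$ and $\cM'\to{\rm pt}$ be admissible, and let
$g':\cM'\to B$ be any morphism. Then
\[ \int_{\cM'\times_B\cM}a'\,a=\int_{\cM'}a'\cdot g'^*g_*a. \]
In particular, if $B$ is connected, the integral of $a$ over any fibre of
$g$ equals $\rk(g_*a)$.

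{\rm (iii)} Let $\cM_1\to\cM_2$ be a morphism of proper quasi-smooth stacks
which is an isomorphism on classical truncations and has relative tangent
complex $\cG[-2]$ for a vector bundle $\cG$. Then
$\int_{\cM_2}a=\int_{\cM_1}e(\cG)\,a$.

{\rm (iv)} If $\cM'\subset\cM$ is the derived zero locus of a section of a
vector bundle $\cG$, then $\int_{\cM'}a=\int_\cM e(\cG)\,a$.

{\rm (v)} Suppose that $\cM$ has a $T$-equivariant closed embedding into
some $\cA$. Let $\cM^T$ be the derived fixed locus and $N^{\rm vir}$ the
moving part of the tangent complex. Then
\[ \int_\cM a=\int_{\cM^T}\frac{a}{e(N^{\rm vir})}\quad\text{in }\F_p((z)). \]
\end{prop}

\noindent
{\em Proof.}
(i) Given two liftings, compare each with the resulting morphism
$\cM\to B\times\cA\times\cA'$. This morphism factors through the graph
$\cM\to\cM\times\cA'$, which is a base change of the diagonal of $\cA'$. Now
use $\Delta_*(1)/[\cA']=1$ and $[\cA\times\cA']=[\cA]\times[\cA']$.

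(ii), (iv) These follow from the compatibility of virtual classes with the
Gysin pullbacks along the diagonal of $B$ and along the zero section of
$\cG$.

(iii) Both stacks have the same intrinsic normal cone. It lies in the
obstruction bundle stack of $\cM_1$, which embeds into that of $\cM_2$ with
quotient $\cG$. So this is the excess intersection formula.

(v) This is virtual localization \cite{GP99,KP21,AKLPR22}. We recall why the
usual proof applies. On an orbifold, some power of any line bundle descends
to the coarse space, so by \eqref{pseries} the Euler class of the bundle is
nilpotent. Hence $z$ is nilpotent on $\cA\setminus\cA^T$, and on a fixed
locus the Euler classes of bundles with non-zero weights become invertible
once $z$ is inverted. This gives the formula for $\cA$. Apply it to $i_*a$.
The restriction of $i_*a$ to $\cA^T$ is the direct image of $a$ from
$\cM\times_\cA\cA^T$. Finally, (iii) applies to
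$\cM^T\to\cM\times_\cA\cA^T$, with a bundle $\cG$ of class
$N_{\cA^T/\cA}-N^{\rm vir}$. \hfill $\Box$

\begin{rem}
Stacks of stable maps carry their natural derived structures \cite{STV15}.
An embedding of the target into $\P^N$ embeds them into a smooth proper
stack of stable maps to $\P^N$ \cite{FP97}. This makes all proper morphisms
used below admissible, also after taking fibre products, fixed loci and
quotients by finite groups.
\end{rem}

\section{The Euler class $e(\cF)$}

In this section all stacks are classical. For a curve class $\beta\neq0$ on
$X$, let $\cM(X,\beta)$ be the stack of stable maps $\varphi:(C,x,y)\to X$
of class $\beta$ with $\varphi(x)=x_0$. Let $\cM^\circ(X,\beta)$ be the open
substack where $\varphi(y)\neq x_0$. We denote the projection of any family
of curves by $\pi$, and write $L$ for $\varphi^*L$. The sheaf
\[ \cF:=\pi_*L(-x) \]
is a vector bundle of rank $e:=L\cdot\beta$. The hypothesis \eqref{hyp} is
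used only in the next statement.

\begin{prop}\label{euler}
Suppose that $p^n>\dim\cM(X,\beta)$ for all $\beta$ with
$0<\deg\beta\leq b$. Then $e(\cF)=0$ in $h(\cM^\circ(X,\beta))$ for all these
$\beta$.
\end{prop}

We first prove the vanishing for a simpler bundle $\overline\cF$, and then
compare the two bundles.

Embed $X$ by $L$ and $H$ into a product of two projective spaces. The
stable maps to this product which send $x$ to $x_0$ form a smooth stack
$\widetilde\cM\supset\cM(X,\beta)$. Its boundary is a normal crossing
divisor, whose local branches are defined by the smoothing parameters of
the nodes \cite{FP97}. A node cuts the curve into two halves. Let $B$ be one
of them, $d_B$ its $L$-degree, and $\Delta_B$ the branch of the boundary
along which the node persists. \'Etale locally on $\widetilde\cM$, the half
$B$ sweeps out an effective Cartier divisor $\cB$ on the universal curve,
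lying over $\Delta_B$. The bundle $\cO(\cB)$ has degree $-1$ on the component
of $B$ at the node, degree $1$ on the other component at the node, and
degree $0$ on all remaining components.

\begin{dfn}
The {\bf spine} of $(C,x,y)$ is the chain of components joining $x$ to $y$.
If a node separates $x$ from $y$, the half containing $x$ is a {\bf head}.
All other nodes are {\bf side nodes}. At a side node, the half not
containing the spine is a {\bf tail}. We put
\[ \overline L:=L\Big(\sum_{B\text{ tail}}d_B\cB\Big),\qquad
\overline\cF:=\pi_*\overline L(-x). \]
\end{dfn}

The bundle $\overline L$ has degree zero on every component off the spine.
Its degree $\overline d(R)$ on a component $R$ of the spine is the total
$L$-degree of $R$ and of the tails attached to $R$.

\begin{lemma}\label{spine}
If $p^n>\dim\cM(X,\beta)$, then $e(\overline\cF)=0$ in $h(\cM(X,\beta))$.
\end{lemma}

\noindent
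{\em Proof.}
For $0\leq i\leq e$ put
\[ \overline L_i:=\overline L\Big(-ix-\sum_{B\text{ head}}\max(i-d_B,0)\,\cB\Big). \]
This bundle has total degree $e-i$, and degree $\max(d_B-i,0)$ on a head
$B$. So it has non-negative degree on every component. For $i<e$ consider
the natural map
\[ \pi_*\overline L_{i+1}\to\pi_*\overline L_i(-x) \]
of vector bundles of rank $e-i$. On a fibre, a section in its kernel
vanishes outside the largest head $B$ with $d_B\leq i$. It then vanishes on
$B$ too, because $\overline L_{i+1}$ is trivial on $B$. So the map is an
isomorphism. Hence $\overline\cF$ has a filtration with quotients
\[ J_i:=x^*\overline L_i=\omega^i\Big(-\sum_{B\text{ head}}\max(i-d_B,0)\,\Delta_B\Big),
\qquad 1\leq i\leq e, \]
where $\omega$ is the cotangent line at $x$. On the open substack where no
head satisfies $0<d_B<i$, we have $J_i=J_1^{\otimes i}$.

Take a point of $\cM(X,\beta)$. Let $R$ be the first component of the spine,
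counted from $x$, with $\overline d(R)>0$, and let $x_R$ be the point where
the spine enters $R$. By \eqref{hyp}, everything before $R$ is contracted to
$x_0$, so $\varphi(x_R)=x_0$. Inside the fibre of $\overline\cF$, the
hyperplane $H^0(\overline L_2)$ consists of the sections whose restriction
to $R$ vanishes doubly at $x_R$. Therefore the fibre of $J_1$ is the
cotangent line of $R$ at $x_R$. The automorphisms of the stable map act on
$R$ through a cyclic group of rotations, say of order $q$. We claim that
\begin{equation}\label{pq}
\overline d(R)\geq pq.
\end{equation}
If $R$ is not contracted, it covers a rational curve through $x_0$ with a
degree divisible by $q$, and \eqref{hyp} applies. If $R$ is contracted, then
some tail attached to $R$ has a non-contracted component through $x_0$, so
this tail has $L$-degree at least $p$. The rotations move it to $q$
different tails. This proves \eqref{pq}.

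For $1\leq q\leq e/p$, let $O_q\subset\cM(X,\beta)$ be the open substack
where the automorphisms act trivially on $J_1^{\otimes q}$ and no head
satisfies $0<d_B<pq$. By \eqref{pq} these substacks cover $\cM(X,\beta)$. On
$O_q$ the bundle $J_1^{\otimes q}$ descends to the coarse space, which has
dimension less than $p^n$. Hence
\[ e(J_{pq})=[p]\big(e(J_1^{\otimes q})\big)=e(J_1^{\otimes q})^{p^n}=0
\quad\text{on }O_q. \]
By Remark \ref{cover}, the product $e(\overline\cF)=\prod_ie(J_i)$
vanishes. \hfill $\Box$

\begin{lemma}\label{compare}
Let $\phi:\cG\to\cG'$ be a homomorphism of vector bundles of the same rank
on a complex variety $Y$. Suppose that $\phi$ is an isomorphism outside a
closed subvariety $D$, and has locally constant rank on $D$, with image
$\cI$. If $e(\cI)=0$ in $h(D)$, then $e(\cG)=e(\cG')$.
\end{lemma}

\noindent
{\em Proof.}
Let $O$ be a small closed regular neighbourhood of $D$. The bundle $\cI$
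extends to $O$, still with zero Euler class. Over $O$ there are continuous
splittings $\cG=\cI\oplus\cG_1$ and $\cG'=\cI\oplus\cG'_1$ with
$\phi={\rm id}\oplus\phi_1$.

Glue two copies of $Y$ along the closure of $Y\setminus O$. We obtain a
space $\widehat Y$ with a folding map $f:\widehat Y\to Y$. Using $\phi$, glue
$\cG$ on the first copy and $\cG'$ on the second to a bundle $\widehat\cG$.
The class $c:=e(\widehat\cG)-f^*e(\cG)$ vanishes on the first copy. It also
vanishes on $\widehat O:=f^{-1}(O)$, where both terms are multiples of
$f^*e(\cI)$. The first copy is a retract, both in $\widehat Y$ and in
$\widehat O$, and by excision the kernels of the two restrictions to it are
both equal to $h(O,\partial O)$. Hence $c=0$. Restricting to the second copy
gives the claim. \hfill $\Box$

\medskip

\noindent
{\em Proof of Proposition \ref{euler}.}
We use induction on $\deg\beta$. Let $\widetilde Y$ be a smooth variety
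approximating $\widetilde\cM$, and let $Y\subset\widetilde Y$ be the preimage
of $\cM^\circ(X,\beta)$. It suffices to show that $e(\cF)=0$ in $h(Y)$. We
pass from $L$ to $\overline L$ by moving the degree towards the spine, one
level at a time. The levels are those of the radially aligned curves of
\cite{RSW19}.

\medskip

{\bf Step 1. Ordering the components.}
For a component $v$ of a fibre, let its radius $\rho_v$ be the product of
the smoothing parameters of the nodes between $v$ and the spine. It is a
function on an \'etale neighbourhood in $\widetilde Y$, defined up to a unit.
Let $\kappa_v>0$ be the degree on $v$ of
$\omega_C(x+y)\otimes(L\otimes H)^{\otimes3}$, and put
$\kappa:=\sum_v\kappa_v$. When a node is smoothed, the radii of the two
adjacent components become equal and their weights are added. So the ideals
\[ \prod_{v,v'}(\rho_v,\rho_{v'})^{\kappa_v\kappa_{v'}} \]
glue to a sheaf of ideals on $\widetilde Y$. Make it invertible by a
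projective birational morphism $\mu:\widetilde Y'\to\widetilde Y$ with
$\widetilde Y'$ smooth. Locally on $\widetilde Y'$ the radii are then totally
ordered by divisibility. Listing each $\rho_v$ exactly $\kappa_v$ times, we
obtain local equations
\[ 1=\rho_1\mid\rho_2\mid\cdots\mid\rho_\kappa \]
of globally defined divisors.

Put $Y':=\mu^{-1}(Y)$. The map $h(Y)\to h(Y')$ is injective. Indeed, a class
in its kernel extends to a class $a$ on an open neighbourhood of $Y$ in
$\widetilde Y$. Since $\mu$ is proper, we have $\mu^*a=0$ after shrinking
this neighbourhood. Then $a\cdot\mu_*(1)=0$, and $\mu_*(1)$ is a unit because
it has rank one. So it suffices to prove the vanishing on $Y'$.

\medskip

{\bf Step 2. The intermediate bundles.}
Let a side node with tail $B$ join the components $v\not\subset B$ and
$v'\subset B$. On the family of curves over $\widetilde Y'$, blow up the
ideals $\cO(-\cB)+(\rho_j/\rho_v)$ for all $j$ with
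$\rho_v\mid\rho_j\mid\rho_{v'}$. This replaces the node by a chain of
rational curves, one for each radius strictly between $\rho_v$ and
$\rho_{v'}$. Doing this at all side nodes, we obtain a family of nodal
curves in which every side node joins two components of consecutive radii
$\rho_j\neq\rho_{j+1}$. We call $j$ the level of the node.

Let $\cB_j$ be the sum of the divisors $d_B\cB$ over the tails of the new
family at the nodes of level $j$. For $1\leq j\leq\kappa$ put
\[ L_j:=L(\cB_j+\cdots+\cB_{\kappa-1}),\qquad \cF_j:=\pi_*L_j(-x). \]
The bundle $L_j$ has degree zero on all components beyond the radius
$\rho_j$, and non-negative degree on the others. So $\cF_j$ is a vector
bundle of rank $e$. We have $\cF_\kappa=\cF$. The divisor of an old tail
pulls back to the sum of the divisors of the tails along the inserted
chain, so $L_1$ is the pullback of $\overline L$, and $\cF_1=\overline\cF$.

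\medskip

{\bf Step 3. The comparison.}
The natural map $\cF_{j+1}\to\cF_j$ is an isomorphism outside the divisor
$D_j:=\{\rho_{j+1}/\rho_j=0\}$. Over a point of $D_j$, let $C^{\rm in}$ be the
union of the components whose radius divides $\rho_j$. It is connected and
contains the spine. The equation of $\cB_j$ does not vanish identically on
any component of $C^{\rm in}$, and $L_j$ is trivial on the rest of the curve.
Hence the kernel of
\[ H^0(L_{j+1}(-x))\to H^0(L_j(-x)) \]
consists exactly of the sections vanishing on $C^{\rm in}$. On $C^{\rm in}$
we have $L_{j+1}=L$, and every section of $L_{j+1}(-x)$ on $C^{\rm in}$
extends to the whole curve. So the image is identified with
$H^0(C^{\rm in},L(-x))$.

The nodes of level $j$ persist along $D_j$, so the curves $C^{\rm in}$ form a
flat family over $D_j$. Stabilization maps each connected component of
$D_j\cap Y'$ to some $\cM^\circ(X,\beta')$, and on this component the image
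of $\cF_{j+1}\to\cF_j$ is the pullback of the bundle $\cF$ of that stack. We
have $\beta'\neq0$ because $\varphi(x)\neq\varphi(y)$. We have
$\deg\beta'<\deg\beta$ because at least one tail of the original stable map
has been removed, and by stability a tail is never contracted.

By the induction hypothesis the image has zero Euler class. Lemmas
\ref{compare} and \ref{spine} now give, on $Y'$,
\[ e(\cF)=e(\cF_\kappa)=\cdots=e(\cF_1)=e(\overline\cF)=0. \]
\hfill $\Box$

\section{Scaled curves}

We need a compactification of the space of configurations on the affine
line in which points may collide, but never reach the point at infinity.

Let $r\geq0$. To $(a_1,\dots,a_r)\in\C^r$ and $a_0:=0$ we attach the stable
map
\[ \P^1\to(\P^1)^{r+1},\qquad s\mapsto(s-a_0,\dots,s-a_r), \]
with one marked point $x=\infty$. This embeds $\C^r$ into the projective
variety of one-pointed stable maps of multidegree $(1,\dots,1)$. The group
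$T=\C^*$ acts by scaling all coordinates, and the symmetric group $\fS_r$
permutes the last $r$ of them.

\begin{dfn}
Let $S_r$ be a projective $T\times\fS_r$-equivariant resolution of the
closure of $\C^r$ which is an isomorphism over $\C^r$. Let $\Sigma\to S_r$ be
the universal curve. The zero of the $i$-th coordinate is a section $a_i$ of
$\Sigma$. We put
\[ y:=a_0,\qquad D:=a_0+a_1+\cdots+a_r. \]
In a fibre of $\Sigma$, the non-contracted components are the {\bf leaves},
and the preimage of $(\infty,\dots,\infty)$ is the {\bf trunk}.
\end{dfn}

\begin{lemma}\label{scaled}
{\rm (i)} The trunk contains $x$ and all nodes. Each leaf meets it in one
point and carries at least one $a_i$. The fibres with only one leaf are
those over $\C^r$, and there the trunk is the point $x$.

{\rm (ii)} Over a $T$-fixed point, $T$ acts trivially on the trunk. Each leaf
is $\P^1$ with its standard action, is attached at $\infty$, and meets $D$ in
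a positive multiple of $0$.

{\rm (iii)} Non-equivariantly, $\int_{[S_r/\fS_r]}e(y^*\cO(D))^r=1$.
\end{lemma}

\noindent
{\em Proof.}
(i) Every fibre is the limit of a family with $a_i\in\C((\epsilon))$. Call
$i$ and $j$ equivalent if $a_i-a_j\in\C[[\epsilon]]$. The function $s-a_i$ is
non-constant on exactly one component of the limit and is a coordinate on
it. There $s-a_j$ differs from $s-a_i$ by a constant if $j$ is equivalent to
$i$, and equals $\infty$ otherwise. So the leaves correspond to the
equivalence classes, and their images meet only in $(\infty,\dots,\infty)$.
By stability, every maximal contracted subtree meets at least two leaves, so
it is mapped to this point. If there is only one class, the limit lies in
$\C^r$.

(ii) At a fixed point the image of every leaf is $T$-invariant, so the
constants just mentioned vanish. Every component of the trunk has at least
three special points.

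(iii) Put $D':=a_1+\cdots+a_r$. The $0$-th coordinate trivializes the tangent
line at $y$. Hence $\pi_*(\cO(D')|_{ry})$ has a filtration with $r$ quotients
isomorphic to $y^*\cO(D)$. Its canonical section vanishes only where all
$a_i$ equal $y$, that is, at the origin of $\C^r$. On $\C^r$ this section is
given, up to signs, by the elementary symmetric functions. So its zero locus
is a fibre of the proper morphism $[\C^r/\fS_r]\to\C^r$ defined by these
functions. The general fibre is a reduced point without automorphisms, and
the claim follows from \ref{rules}(ii) and (iv). \hfill $\Box$

\medskip

For $1\leq m\leq r+1$, let $S_{r,m}\subset S_r^T$ be the open and closed
subset where $y$ has multiplicity $m$ in $D$. On it $e(y^*\cO(D))=[m](z)$.
For $f\in\F_p[[\lambda,z]][z^{-1}]$ we define
\[ \Lambda_r(f):=\sum_{m=1}^{r+1}f([m](z),z)
\int_{[S_{r,m}/\fS_r]}\frac1{e(N_{S_{r,m}/S_r})}\;\in\;\F_p((z)). \]
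These functionals detect poles.

\begin{prop}\label{poles}
If $\Lambda_r(f)\in\F_p[[z]]$ for all $r\geq0$, then $f\in\F_p[[\lambda,z]]$.
\end{prop}

\noindent
{\em Proof.}
Put $g_j:=\prod_{i=1}^j(\lambda-[i](z))$. Successive division gives elements
$b_j\in\F_p((z))$ such that, for every $r$,
\[ f\equiv b_0g_0+\cdots+b_rg_r\pmod{g_{r+1}}. \]
The functional $\Lambda_r$ is $\F_p((z))$-linear and kills the multiples of
$g_{r+1}$. So $\Lambda_r(f)=\sum_{j\leq r}b_j\Lambda_r(g_j)$. By localization,
$\Lambda_r(g_j)$ is the equivariant integral of $g_j(e(y^*\cO(D)),z)$ over
$[S_r/\fS_r]$. It therefore lies in $\F_p[[z]]$, and for $j=r$ it is a unit
by \ref{scaled}(iii). By induction on $r$, all $b_r$ lie in $\F_p[[z]]$.

Suppose that $k>0$ and $z^kf\in\F_p[[\lambda,z]]$. Since
$g_j\equiv\lambda^j\pmod z$, the Taylor coefficients of $z^kf$ modulo $z$ are
the residues of the $z^kb_j$ modulo $z$, which are zero. Thus
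$z^{k-1}f\in\F_p[[\lambda,z]]$, and the claim follows. \hfill $\Box$

\section{The integrals $I_j(\xi)$}\label{s-int}

We now prove Proposition \ref{vanish}. Fix $b$, and take $n$ as in
Proposition \ref{euler}. All stacks of maps and all fibre products in this
section are derived.

Consider a $G$-fixed point of $\cM(W,\xi)$. The component containing $x$ is
either contracted, or it is mapped into the fixed divisor of $W$ through
$w$. In both cases $T_xC$ has weight zero. So $\psi$ is nilpotent on the
fixed locus, and by localization $I_j(\xi)=0$ for large $j$. Write
\[ \frac1{z+_h\psi}=\sum_{j\geq0}\gamma_j(z)\psi^j,\qquad
f_\xi(\lambda,z):=\sum_{j\geq0}\gamma_j(z)\,I_j(\xi)\;\in\;\F_p[[\lambda,z]][z^{-1}], \]
and put $f_0:=0$. The Laurent series $\gamma_j$ has a pole of order exactly
$j+1$. Looking at the largest $j$ with $I_j(\xi)\neq0$, we see that
\begin{equation}\label{polar}
f_\xi\in\F_p[[\lambda,z]]\quad\Longrightarrow\quad I_j(\xi)=0\text{ for all }j.
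\end{equation}
In view of Proposition \ref{poles}, our aim is to identify $\Lambda_r(f_\xi)$
with an equivariant integral over a proper stack.

\begin{dfn}
Over an open subset of $\Sigma$ where $D$ has the equation $g=0$, put
\[ \cW:=\{(\sigma,w')\in\Sigma\times W\mid t(w')=g(\sigma)\}. \]
By means of the action of $G$, these pieces glue to a scheme $\cW$ which is
flat over $\Sigma$ and projective over $\Sigma\times U$. The same
construction for the divisor $m\cdot0$ on $\P^1$ gives
$\cW_m\to\P^1\times U$.
\end{dfn}

The morphism $\cW\to\Sigma\times U$ is an isomorphism outside
$D\times(U\setminus U_0)$. The group $T\times\fS_r$ acts on $\cW$, and the
natural morphism $\cW\to[W/G]$ is invariant. So line bundles on $W$ induce
equivariant line bundles on $\cW$, which are trivial on $\Sigma\times\{u\}$.
In particular, $\alpha$ is defined on $\cW$, and curves in $\cW$ have classes
in $\Hom(\Pic W,\Z)$. The same applies to $\cW_m$. Over $\A^1\subset\P^1$, an
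element $\tau\in T$ acts on $\cW_m$ by $(s,w')\mapsto(\tau s,\tau^mw')$.

\begin{dfn}
Consider the pairs consisting of a point $s\in S_r$ and a stable map
$\varphi:(C,x,y)\to\cW_s$ of class $\xi$ with the following properties. The
map $C\to\Sigma_s$ has degree one over every component and sends $x,y$ to
$x,y$, and the image of $x$ in $U$ is $u$. We denote by $\cN_{r,\xi}$ the
quotient of the stack of these pairs by $\fS_r$.
\end{dfn}

\begin{lemma}\label{qs}
The stack $\cN_{r,\xi}$ is proper and quasi-smooth.
\end{lemma}

\noindent
{\em Proof.}
It is proper because $\cW$ is projective over $V$ and all curves lie over
the image of $u$ in $V$. The morphism $\cW\to S_r$ is smooth away from the
nodes of $\Sigma$ and from $D$. Over a neighbourhood of a node or of a point
of $D$, the scheme $\cW$ is cut out by one function in a smooth
$S_r$-scheme. Thus $\varphi^*T_{\cW/S_r}$ has amplitude $[0,1]$, and its first
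cohomology sheaf is a direct sum of quotients of $\cO_C$. As
$H^1(C,\cO_C)=0$, we get $H^2(C,\varphi^*T_{\cW/S_r})=0$. So the stack of
stable maps is quasi-smooth. The conditions at $x$ and $y$ are pullbacks of
regular embeddings. \hfill $\Box$

\medskip

The $T$-fixed locus of $\cN_{r,\xi}$ is built from the following pieces.

\begin{dfn}
Let $\cV_{m,\eta}$ be the stack of stable maps $(C,x,y)\to\cW_m$ of class
$\eta$ and of degree one over $\P^1$, such that $y$ lies over $0$, and $x$ is
the point over $\infty$ on the component dominating $\P^1$. Let
$\cV'_{m,\eta}$ be the same stack without the point $y$.
\end{dfn}

These stacks are quasi-smooth, as in \ref{qs}. At a $T$-fixed point the
dominating component is contracted in $U$, and all other components lie over
$0$. The absence of components over $\infty$ is an open and closed condition
on fixed stable maps. Hence the fixed loci are proper over $U$ via $\ev_x$,
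and we can define
\[ \Phi_{m,\eta}:=(\ev_x)_*\Big(\frac{\ev_y^*\alpha}{e(N^{\rm vir})}
\Big|_{\cV^T_{m,\eta}}\Big)\;\in\;h(U)((z)). \]

\begin{lemma}\label{rank}
We have $\rk\Phi_{m,\eta}=f_\eta([m](z),z)$.
\end{lemma}

\noindent
{\em Proof.}
By \ref{rules}(ii) we may integrate over the fibre at $u$. There the
dominating component is $\P^1\times\{u\}$. If $\eta=0$, there is no other
component, and $\ev_y^*\alpha=0$. Otherwise the rest of the curve is a stable
map to $W$, attached at $w$.

Attaching $\P^1\times\{u\}$ defines a morphism from $\cM(W,\eta)$ to the fibre
of $\cV_{m,\eta}$ at $u$. It is $T$-equivariant if $T$ acts on $W$ through
$\tau\mapsto\tau^m$. The attached component has trivial normal bundle and a
prescribed point over $\infty$, so it contributes neither deformations nor
obstructions. The position of the node on it is fixed by the condition at
$y$. So the virtual normal bundle of this morphism is the line of smoothings
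of the node, which has Euler class $z+_h\psi$. Thus the two fixed loci agree,
and
\[ \rk\Phi_{m,\eta}=\int_{\cM(W,\eta)^T}
\frac{\ev_y^*\alpha}{(z+_h\psi)\,e(N^{\rm vir})}, \]
where $N^{\rm vir}$ now refers to $\cM(W,\eta)$. Expand in powers of $\psi$
and apply \ref{rules}(v). Restriction from $G$ to $T$ replaces $\lambda$ by
$[m](z)$. \hfill $\Box$

\medskip

Let $S'$ be a connected component of $S_{r,m}$. Number the leaves over $S'$
by $0,\dots,k$, with $y$ on the leaf $0$, and let $m_0=m,m_1,\dots,m_k$ be the
degrees of $D$ on them. The trunk $\Sigma_\infty$ carries the point $x$ and
the points $y_0,\dots,y_k$ where the leaves are attached.

Let $\cQ_\beta$ be the stack over $S'$ of stable maps
\[ (C_\infty,x,y_0,\dots,y_k)\to\Sigma_\infty\times U \]
which have class $\beta$ in $U$, have degree one over every component of
$\Sigma_\infty$, and respect the marked points. For $k=0$ the trunk is a
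point. Then $\cQ_\beta$ is the stack of two-pointed stable maps to $U$, and
$\cQ_0:=U$. Using evaluation at $y_1,\dots,y_k$, form
\[ \cQ_\beta\times_{U^k}\prod_{i=1}^k(\cV'_{m_i,\eta_i})^T. \]
Take the disjoint union over all components $S'$ of $S_{r,m}$ and over all
classes with $\beta+\eta_1+\cdots+\eta_k=\zeta$, where $U$ is regarded as the
fibre $\{t=1\}$ of $W$. We denote the quotient of this union by $\fS_r$ by
$\cR_{m,\zeta}$. It is quasi-smooth, and $\ev_x:\cR_{m,\zeta}\to U$ is proper.
For $v\in U$, we denote the fibre of $\ev_x$ at $v$ by $\cR_{m,\zeta}(v)$.

\begin{lemma}\label{fixed}
There are virtual bundles $N_\cR$ with non-zero weights on the stacks
$\cR_{m,\zeta}$ such that
\begin{equation}\label{loc}
\int_{\cN_{r,\xi}}\ev_y^*\alpha=\sum_{m=1}^{r+1}\;\sum_{\zeta+\eta=\xi}\;
\int_{\cR_{m,\zeta}(u)}\frac{\ev_{y_0}^*\Phi_{m,\eta}}{e(N_\cR)}.
\end{equation}
The sum of the terms with $\deg\zeta=0$ equals $\Lambda_r(f_\xi)$.
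\end{lemma}

\noindent
{\em Proof.}
A fixed point of $\cN_{r,\xi}$ lies over some $S'$. By \ref{scaled}(ii), its
curve is the union of the preimage $C_\infty$ of the trunk and of one fixed
curve over each leaf. So the fixed points are exactly those obtained by
gluing from the fixed points of the stacks
\[ \cQ_\beta(u)\times_{U^{k+1}}\Big(\cV_{m,\eta}\times\prod_{i=1}^k\cV'_{m_i,\eta_i}\Big), \]
where $\cQ_\beta(u)$ is the fibre of $\ev_x$ at $u$. The group $T$ acts
trivially on $\cQ_\beta$.

We compare tangent complexes. Apart from $T_{S_r}$, the tangent complex of
$\cN_{r,\xi}$ has two parts. The first is
$R\Gamma(C,\varphi^*T_{\cW/\Sigma}(-x))$. By the normalization sequence at the
points $y_i$, it agrees with the corresponding part for the fibre product
over $U^{k+1}$. The second governs the map $C\to\Sigma_s$. It is the fibre of
the map from the deformation complex of $(C,x,y)$ to that of
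$(\Sigma_s,x,y)$, because the derived direct image of $\cO_C$ is
$\cO_{\Sigma_s}$. Cutting a curve at a node removes from its deformation
complex the line of smoothings of this node. So the gluing morphism has
virtual normal bundle
\begin{equation}\label{normal}
N_{S'/S_r}+\sum_{i=0}^k\big(T_{y_i}C_\infty-T_{y_i}\Sigma_\infty\big)\otimes T_\infty\P^1,
\end{equation}
where the tangent space of a point is zero. Every term has non-zero weights.

Hence gluing identifies the derived fixed locus of $\cN_{r,\xi}$ with the
disjoint union of the stacks $\cR_{m,\zeta}(u)\times_U\cV^T_{m,\eta}$. Its
virtual normal bundle is the sum of that of $\cV^T_{m,\eta}$ and of $N_\cR$,
where $N_\cR$ is the sum of \eqref{normal} and of the virtual normal bundles
of the $(\cV'_{m_i,\eta_i})^T$. Note that $N_\cR$ is defined on the whole of
$\cR_{m,\zeta}$. Formula \eqref{loc} follows from \ref{rules}(v) and (ii).

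If $\deg\zeta=0$, then every curve in $\cR_{m,\zeta}(u)$ is contracted to $u$
in $U$. Since $\cW\to\Sigma\times U$ is an isomorphism near
$\Sigma\times\{u\}$, stability forces this curve to be the corresponding part
of $\Sigma_s\times\{u\}$. Thus $\zeta=0$ and $\cR_{m,0}(u)=[S_{r,m}/\fS_r]$.
Moreover $N_\cR=N_{S_{r,m}/S_r}$, and $\ev_{y_0}$ is constant. The last
assertion now follows from Lemma \ref{rank}. \hfill $\Box$

\medskip

In the remaining terms we may move the point $u$ to the zero section of
$\cE$. This is where we use that $U$ is the total space of the whole linear
system.

\begin{lemma}\label{zero}
If $\deg\zeta\leq b$ and $a\in h(U)$ has rank zero, then
\[ \int_{\cR_{m,\zeta}(u)}\frac{\ev_{y_0}^*a}{e(N_\cR)}=0. \]
\end{lemma}

\noindent
{\em Proof.}
By \ref{rules}(ii) we may replace $u$ by $u_0:=(x_0,0)\in U$. On the
components with $\beta=0$ the map $\ev_{y_0}$ is constant, so they contribute
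nothing.

Let $\beta\neq0$. In any family over a classical base, the map
$C_\infty\to V$ is constant along the fibres and vanishes at $x$. So the map
$C_\infty\to U$ factors through the zero section $X\subset U$. Define $\cR'$
in the same way as this part of $\cR_{m,\zeta}(u_0)$, but with stable maps to
$\Sigma_\infty\times X$ sending $x$ to $x_0$. It is quasi-smooth, and its
morphism to $\cR_{m,\zeta}(u_0)$ identifies the classical truncations. By
\eqref{kernel} and $R\Gamma(C_\infty,\cO(-x))=0$, the relative tangent complex
of this morphism is
\[ R\pi_*\cE(-x)[-1]=\pi_*L(-x)[-2]=\cF[-2]. \]
Here $\cF$ is pulled back along the $T$-invariant morphism to
$\cM(X,\beta)$ which stabilizes $(C_\infty,x,y_0)\to X$. By
\ref{rules}(iii), the contribution to the integral equals
\[ \int_{\cR'}\frac{e(\cF)\,\ev_{y_0}^*a}{e(N_\cR)}. \]

The numerator already vanishes on $\cM(X,\beta)$. Indeed, $e(\cF)$ vanishes on
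$\cM^\circ(X,\beta)$ by Proposition \ref{euler}. The class $a|_X$ vanishes on
a small ball around $x_0$, so $\ev_y^*a$ vanishes on the preimage of this
ball. These two open sets cover $\cM(X,\beta)$, and Remark \ref{cover}
applies. \hfill $\Box$

\medskip

\noindent
{\em Proof of Proposition \ref{vanish}.}
We use induction on $\deg\xi\leq b$. Consider a term of \eqref{loc} with
$\deg\zeta>0$. Then $\deg\eta<\deg\xi$, so $f_\eta=0$ by the induction
hypothesis. By Lemma \ref{rank} the class $\Phi_{m,\eta}$ has rank zero, and
by Lemma \ref{zero} the term vanishes. Therefore
\[ \Lambda_r(f_\xi)=\int_{\cN_{r,\xi}}\ev_y^*\alpha\;\in\;\F_p[[z]]
\qquad\text{for all }r\geq0. \]
By Proposition \ref{poles} and \eqref{polar}, all $I_j(\xi)$ vanish.
\hfill $\Box$

\section{Hyperplane sections and Delsarte hypersurfaces}

\begin{coro}\label{lines}
Let $Y\subset\P^N$ be an irreducible complex projective variety of dimension
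at least two, possibly singular. Let $Z$ be its generic hyperplane section,
regarded as a variety over the function field of the dual projective space.

{\rm (i)} If $Z$ is ruled, in particular if it is rational, then $Y$ is
covered by lines.

{\rm (ii)} If $Z$ is birational to a conic bundle, then $Y$ is covered by
lines or by conics.
\end{coro}

\noindent
{\em Proof.}
Let $X\to Y$ be a projective resolution, $L$ the pullback of $\cO(1)$, and
$V:=H^0(\P^N,\cO(1))$. The proof of Theorem \ref{general} uses only that
$V\otimes\cO_X\to L$ is surjective, so it applies even if $Y$ lies in a
hyperplane. The variety $Z_V$ is birational to a base change of $Z$. Take any
point $x_0\in X$ at which $X\to Y$ is a local isomorphism. By Theorem
\ref{general}, it lies on a rational curve $C$ with $L\cdot C\leq1$ in case
(i), and with $L\cdot C\leq2$ in case (ii). The image of $C$ in $Y$ is a curve
of degree $L\cdot C$. \hfill $\Box$

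\medskip

For simplices, Theorem \ref{main} has a consequence over $\C$. Let $P$ be a
lattice simplex of dimension $d\geq2$ with vertex set $A$, and let
$M_A\subset M$ be the lattice generated by the differences of the vertices.
The finite group $\Gamma:=\Hom(M/M_A,\C^*)\subset\T^d$ acts by translations
on the {\bf Delsarte hypersurface}
\[ Z_1:=\Big\{\sum_{m\in A}{\bf t}^m=0\Big\}\subset\T^d_\C. \]

\begin{coro}\label{linear}
The variety $Z_1$ is $\Gamma$-equivariantly birational to a linear
representation of $\Gamma$ if and only if $\lw(P)=1$.
\end{coro}

\noindent
{\em Proof.}
If $\lw(P)=1$, then a projection $\T^d\to\T^{d-1}$ is birational on $Z_1$, and
$\Gamma$ acts linearly on $\T^{d-1}\subset\C^{d-1}$. Conversely, the ratios of
the coefficients $c_m$ define a $K$-point of $\T^d/\Gamma$. Its preimage in
$\T^d$ is a $\Gamma$-torsor, and $Z_A$ is the twist of $Z_1$ by this torsor.
A twist of a linear representation is an affine space by Hilbert's Theorem
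90. So $Z_A$ is rational, and $\lw(P)=1$ by Theorem \ref{main}.
\hfill $\Box$

\begin{exam}\label{Klein}
Let $k\geq 2$, and consider the Klein cubic of dimension $k$ with generic
coefficients,
\[ \sum_{i\in\Z/(k+2)}c_i\,z_iz_{i+1}^2=0\quad\text{in }\P^{k+1}_K. \]
Its Newton simplex has width one exactly when $k$ is even
\cite[Example 4.6]{Ba23}. To see the necessity, give the variables integer
weights $\nu_i$, not all equal, and put $\delta_i:=\nu_{i+1}-\nu_i$. Width one
requires $|\delta_i+2\delta_{i+1}|\leq1$ for all $i$. This gives
$\max_i|\delta_i|=1$, and $\delta_{i+1}=\pm1$ forces $\delta_i=\mp1$. So the
signs alternate, and $k$ is even.

For odd $k$ the cubic is therefore not ruled. Rescaling
$z_{k+1},z_k,\dots,z_1$ in turn makes all coefficients except $c_0$ equal to
one. Hence the smooth cubic
\[ c\,z_0z_1^2+z_1z_2^2+\cdots+z_{k+1}z_0^2=0 \]
is not ruled over $\C(c)$ in any odd dimension $k\geq3$. It contains a line,
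so it is unirational and birational to a conic bundle over this field. In
particular, the bound $3$ in Theorems \ref{main} and \ref{general}(ii) cannot
be lowered.
\end{exam}

\end{document}
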